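\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MV}{M_{\mathrm{var}}}
\newcommand{\MC}{M_{\mathrm{con}}}
\newcommand{\QV}{Q_{\mathrm{var}}}
\newcommand{\QC}{Q_{\mathrm{con}}}
\newcommand{\nae}{\textsc{NAE-3Sat}}
\newcommand{\sort}{\textsc{Sort}_4}
\newcommand{\maxcut}{\textsc{Max-Cut}}
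\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The Sum-of-Squares value for random regular CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mohanty, O'Donnell and Paredes proved that the basic SDP value of a random two-eigenvalue CSP equals its spectral bound. We study the same instances at every constant degree of the Sum-of-Squares (SoS) hierarchy. When each variable is in sufficiently many constraints, the spectral bound remains the value at all degrees if and only if it meets an integrality condition, and otherwise we find the loss up to a constant factor. For $\maxcut$ on random $d$-regular graphs, the condition is that $d-1$ be an odd square. For symmetric constraints we identify the limit of the hierarchy exactly: it is the best value of a broadcast process at or below the Kesten--Stigum threshold. The main tool is a local-to-global theorem for pseudo-expectations on bounded-degree graphs.
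\end{abstract}

\section{Introduction}

This paper is about certifying upper bounds on the optimum of a sparse random constraint satisfaction problem (CSP). For $\maxcut$ on a random $d$-regular graph, Friedman's theorem~\cite{Fri08} shows that with high probability (whp) an eigenvalue computation certifies the bound $\frac12+\frac{\sqrt{d-1}}{d}+o(1)$ on the fraction of edges cut. The true optimum is smaller. One would like to know how much of the difference an efficient algorithm can recover, and the standard test is the Sum-of-Squares (SoS) hierarchy, each constant degree of which is a semidefinite program (SDP) of polynomial size.

\paragraph{Prior work.}
Degree $2$ is well understood. Montanari and Sen~\cite{MS16} showed that it does no better than the eigenvalue bound on random regular graphs. Deshpande et al.~\cite{DMOSS19} proved the same for random regular $\nae$, where refutation becomes possible when the number of clauses per variable passes $13.5$. Mohanty, O'Donnell and Paredes~\cite{MOP20} extended this to all constraints given by an edge-signed graph with two eigenvalues, and suggested that the resulting value may be a computational threshold. Musipatla, O'Donnell, Schramm and Wu~\cite{MOSW21} then found the degree-$2$ value for all random Boolean 2CSPs built from matrix polynomial lifts.

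Much less is known at higher degree. Mohanty, Raghavendra and Xu~\cite{MRX20} proved a degree-$4$ lower bound for $\maxcut$ that matches the spectral bound to leading order as $d\to\infty$. Kothari, Potechin and Xu~\cite{KPX24} proved lower bounds of every constant degree for independent sets in sparse Erd\H{o}s--R\'enyi graphs, with a loss that grows with the SoS degree. Yu~\cite{Yu26} lists higher-degree SoS lower bounds on random regular graphs of constant degree as an open problem.

\subsection{Our results}

We use the model of~\cite{MOP20}, recalled in Section~\ref{sec:prelims}. Each variable is in $c$ constraints. Each constraint is an edge-signed graph on $r$ vertices, called an \emph{atom}, with exactly two distinct eigenvalues $\lambda_1,\lambda_2$. Put
\[
 s=\lambda_1+\lambda_2,\qquad k=-\lambda_1\lambda_2,\qquad \alpha=(c-1)k,\qquad \lambda=s+2\sqrt{\alpha}.
\]
The main theorem of~\cite{MOP20} says that the degree-$2$ value is whp $\lambda/(ck)\pm o(1)$. Let $a$ be the largest integer with $a\le\lambda$ and $a\equiv ck \pmod 2$, and let
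\[
 \omega=(\lambda-a)(a+2-\lambda)\in[0,1].
\]
We write $\SOS_{2D}$ for the value of the degree-$2D$ relaxation.

\begin{theorem}\label{thm:main}
For every $r$ there is $c_0$ such that the following holds for $c\ge c_0$. Let $\cI$ be a random $c$-constraint-regular instance of a two-eigenvalue CSP of arity $r$. For every fixed $D\ge ck+1$ and $\eps>0$, whp
\[
 \lambda-\frac{2\omega}{\sqrt\alpha}-\eps\ \le\ ck\cdot \SOS_{2D}(\cI)\ \le\ \lambda-\frac{\omega}{4\sqrt\alpha+2}+\eps .
\]
The lower bound holds for every fixed $D\geq 1$. In particular, the SoS value equals the spectral value at every constant degree if and only if $\lambda$ is an integer congruent to $ck$ modulo $2$.
\end{theorem}

Both cases occur. For the $\sort_4$ (or CHSH) constraint, where $s=0$ and $k=2$, the condition is that $2(c-1)$ be a perfect square. For single edges we need no assumption on the degree.

\begin{theorem}\label{thm:maxcut}
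Fix $d\ge3$, and define $a$ as above with $c=d$, $k=1$, $s=0$. For every fixed $D$, the degree-$2D$ SoS value of $\maxcut$ on a random $d$-regular graph is whp at least $\frac12+\frac{a}{2d}-o(1)$. If $d-1$ is an odd square, this value is whp $\frac12+\frac{\sqrt{d-1}}{d}\pm o(1)$. For every other $d$, and $D\geq d+1$, it is whp smaller than $\frac12+\frac{\sqrt{d-1}}{d}$ by a positive constant.
\end{theorem}

Although the SDP \emph{value} can usually be improved, the two \emph{thresholds} found in~\cite{DMOSS19,MOP20} do not move. Those papers show that the eigenvalue bound refutes $\nae$ for $c\ge14$ and $\sort_4$ for $c\ge7$.

\begin{theorem}\label{thm:thresholds}
For random $c$-constraint-regular $\nae$ with $c\le13$, and for random $c$-constraint-regular $\sort_4$ with $c\le6$, the SoS bound of any fixed degree on the fraction of satisfiable constraints is whp at least $1-o(1)$.
\end{theorem}

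For symmetric constraints we determine the limit of the hierarchy. Let $P:\{\pm1\}^r\to\R$ be invariant under permutations of its inputs. Let $\tau(P,c)$ be the supremum of $\E P$ over symmetric finite-state broadcast processes on the $(c,r)$-biregular tree that lie at or below the Kesten--Stigum (KS) threshold (Definition~\ref{def:tau}).

\begin{theorem}\label{thm:limit}
Let $c\ge3$ and $r\ge2$. Let $\cI$ be a uniformly random $c$-constraint-regular instance with constraint $P$ and no negations, and let $\eps>0$. For every fixed $D$, whp $\SOS_{2D}(\cI)\ge\tau(P,c)-\eps$. For some fixed $D$, whp $\SOS_{2D}(\cI)\le\tau(P,c)+\eps$.
\end{theorem}

This covers $\maxcut$ for every $d\geq 3$. All four lower bounds come from Theorem~\ref{thm:KS}, which says that SoS can imitate any broadcast process at or below the KS threshold. That theorem applies to \emph{every} bounded-degree instance with few short cycles, and it uses neither randomness nor a spectral gap.

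Our results have three limitations. The SoS degree is an arbitrary constant, and we prove no explicit rate of growth with $n$. Theorem~\ref{thm:thresholds} gives the value $1-o(1)$ rather than exactly $1$. Finally, when $\omega>0$ we have an exact formula for the limit only in the setting of Theorem~\ref{thm:limit}.

\subsection{Sketch of our techniques}

A broadcast process on a tree is a genuine distribution. We discard its cumulants on sets of large diameter. What remains is a rule of finite range, so it makes sense on any graph of large girth. Below the KS threshold the discarded part is small in operator norm, provided that the moment matrix is written in the basis of Wick polynomials. Hence the truncated moment matrix is positive definite on every large ball (Section~\ref{sec:KS}).

On the whole graph it may still have negative eigenvalues. We show that these come from a set of ``outlier'' directions of small density. We then add a Gaussian vector to the cumulants, with large variance in the outlier directions and tiny variance in each coordinate. The negative part of the quadratic form turns out to be a squared gradient with respect to this vector. A Gaussian polynomial of degree $D$ satisfies $\E\|\nabla q\|^2\le D\,\E q^2$, and this makes the negative part negligible (Section~\ref{sec:l2g}).

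Section~\ref{sec:models} builds the broadcast processes. The two-eigenvalue property makes certain conditional expectations exactly linear, which reduces the KS condition to a $2\times2$ calculation. Section~\ref{sec:upper} proves the upper bounds.

\subsection{Relationship to work on quiet planting}

Bandeira, Banks, Kunisky, Moore and Wein~\cite{BBKMW21} observed that a solution planted as an exact eigenvector can hide up to the spectral edge, subject to integrality conditions. Kunisky and Yu~\cite{KY24} generalized this to lifts of Ramanujan graphs. These papers conjecture that such plantings are hard to detect, and prove lower bounds for relaxations of degree $2$ in the solution variables. The processes in Section~\ref{sec:models} are modeled on their plantings. In the other direction, Nagda, Raghavan and Thakurta~\cite{NRT25} improved on the spectral bound for graphs of small degree by combining it with local distributions. Our Lemma~\ref{lem:parity} is a closed-form certificate of the same kind. The limit objects in Section~\ref{sec:upper} are versions of the Ramanujan processes of Backhausz, Szegedy and Vir\'ag~\cite{BSV15}.

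We also borrow three ideas from analysis. Lemma~\ref{lem:IMS} is a form of the localization used for many-body Schr\"odinger operators~\cite{CFKS87}. Lemma~\ref{lem:haagerup} adapts Haagerup's inequality~\cite{Haa79}. The averaging over radii in Section~\ref{sec:converse} is a quasicentral approximate unit~\cite{Arv77}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Instances and their relaxations}

A \emph{constraint graph} $\cH$ is a finite simple bipartite graph, without isolated vertices, between a set $V$ of variables and a set of constraints. Distances are measured in $\cH$. An \emph{instance} $\cI$ gives each constraint $f$ a payoff $P_f$, a real function of the neighboring variables $x_v\in\{\pm1\}$. A sequence of constraint graphs is \emph{locally tree-like} if, for each $g$, the fraction of constraints lying on cycles of length at most $g$ tends to $0$.

Polynomials are multilinear, and products are reduced using $x_v^2=1$. We write $x_S=\prod_{v\in S}x_v$ and $\partial_S=\prod_{v\in S}\partial/\partial x_v$. A \emph{pseudo-expectation} of degree $2D$ is a linear functional $\pE$ on polynomials of degree at most $2D$, with $\pE1=1$ and $\pE p^2\ge0$ whenever $\deg p\le D$. A nonnegative function of at most $D$ variables is such a square. When $2D\ge\deg P_f$ for all $f$, we define
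\[
 \SOS_{2D}(\cI)=\max_{\pE}\ \pE\avg_f P_f .
\]
This is nonincreasing in $D$, and $\SOS_2$ is the basic SDP value.

An \emph{atom} is a symmetric $r\times r$ matrix $A_f$ with entries in $\{0,\pm1\}$, zero diagonal, and exactly two distinct eigenvalues $\lambda_1,\lambda_2$. Thus
\begin{equation}\label{eq:quad}
 A_f^2=sA_f+kI,
\end{equation}
and every row has $k$ nonzero entries. Its payoff is $P_f=x^\top A_fx/(rk)$. If each variable is in $c$ atoms with the same two eigenvalues, and $A=\sum_fA_f$, then $\avg_fP_f=x^\top Ax/(ck|V|)$.

In Theorems~\ref{thm:main} and~\ref{thm:thresholds}, $\cH$ is a random $n$-lift of $K_{r,c}$. The constraints over the $j$th constraint of $K_{r,c}$ are copies of a fixed $j$th atom or predicate, applied to independent uniformly random literals. Negating literals conjugates an atom by a diagonal sign matrix, so it preserves the eigenvalues. The predicate $\sort_4$ is $\frac12+P_f$, where $A_f$ is a $4$-cycle with one negative edge. In Theorem~\ref{thm:limit}, $\cH$ is a uniformly random simple $(c,r)$-biregular graph if $r\geq3$, and the subdivision of a uniformly random simple $c$-regular graph if $r=2$. In all these models the expected number of cycles of any fixed length is bounded, so they are locally tree-like in probability.

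Throughout, $b=(c-1)(r-1)$.

\begin{fact}\label{fact:spec}
The following hold whp.
\begin{enumerate}
\item[(a)] \textup{\cite{MOP20}} For random lifts of two-eigenvalue atoms as above, with $c\ge r$, we have $\spec(A)\subseteq[s-2\sqrt\alpha-o(1),\,s+2\sqrt\alpha+o(1)]$.
\item[(b)] \textup{\cite{Fri08}} The least eigenvalue of a random $d$-regular graph is at least $-2\sqrt{d-1}-o(1)$.
\item[(c)] \textup{\cite{Bor20,BDH22}} In the model of Theorem~\ref{thm:limit}, apart from the two simple eigenvalues $\pm\sqrt b$, all eigenvalues of the nonbacktracking matrix of $\cH$ have modulus at most $b^{1/4}+o(1)$.
\end{enumerate}
\end{fact}

We also use Jordan's lemma: given two orthogonal projections on a finite-dimensional space, the space is an orthogonal sum of common invariant subspaces of dimension at most $2$, and on the two-dimensional ones both projections have rank one.

\subsection{Broadcast models}

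\begin{definition}
A \emph{broadcast model} on $\cH$ gives each edge $e$ a finite set of \emph{states}, a law $\pi_e$ of full support on them, and a \emph{spin} in $\{\pm1\}$ for each state. It gives each vertex $u$ a joint law $\mu_u$ for the states of the edges at $u$, with marginals $\pi_e$. If $u$ is a variable, all these states must have the same spin, which we call the spin of $u$. The \emph{value} of the model is $\avg_f\E_{\mu_f}P_f$, where $P_f$ is evaluated on the spins.
\end{definition}

A model restricts to any subgraph by taking marginals. On a tree the laws $\mu_u$ glue to a Markov random field, with probabilities $\prod_u\mu_u/\prod_e\pi_e$.

Let $L^2_0(\pi_e)$ be the space of mean-zero functions of the state of $e$. For distinct edges $e,e'$ at $u$, conditional expectation under $\mu_u$ is a \emph{transfer operator} $L^2_0(\pi_{e'})\to L^2_0(\pi_e)$ of norm at most $1$. Its adjoint is the transfer operator in the reverse direction. For a nonbacktracking walk $\gamma=(e_0,\dots,e_\ell)$, let $M_\gamma$ be the product of the $\ell$ transfer operators along it.

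\begin{definition}
A model is \emph{$(C,\theta)$-bounded} if every state has probability at least $1/C$ and, for every directed edge $e_0$ and every $\ell\ge0$,
\[
 \sum_{\gamma=(e_0,\dots,e_\ell)}\|M_\gamma\|^2\le C\theta^\ell .
\]
A family of models is a \emph{KS family} if for each $\theta>1$ there is $C$ such that all its members are $(C,\theta)$-bounded.
\end{definition}

\begin{definition}\label{def:tau}
A \emph{symmetric model} has one state space, with law $\pi$ and fixed spins, one exchangeable law on $c$ states used at all variables, and one exchangeable law on $r$ states used at all constraints. It has two transfer operators $\MV,\MC$ on $L_0^2(\pi)$. We let $\tau(P,c)$ be the supremum of the values of symmetric models for which $\MV\MC$ has spectral radius at most $b^{-1/2}$.
\end{definition}

There are $O(b^{\ell/2})$ walks $(e_0,\dots,e_\ell)$ from a given $e_0$. By Gelfand's formula, a symmetric model with this spectral radius, placed on all $(c,r)$-biregular graphs, therefore gives a KS family.

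\subsection{Cumulants and Wick polynomials}

Any real function $\kappa$ on the nonempty subsets of $V$ defines a linear functional $m$ on polynomials by
\[
 m(x_S)=\sum_{\text{partitions }\{Z_1,\dots,Z_j\}\text{ of }S}\ \prod_i\kappa(Z_i),\qquad m(1)=1 .
\]
Every functional with $m(1)=1$ arises from a unique $\kappa$, its \emph{cumulants}. If $m$ is a true expectation, then $|\kappa(Z)|$ is bounded in terms of $|Z|$, and $\kappa(Z)=0$ when $Z$ splits into two nonempty independent parts.

Take commuting formal variables with $\xi_v^2=\zeta_v^2=0$, and let $G(\xi)=\prod_v(1+\xi_vx_v)$. Define the \emph{Wick polynomials} $w_S$ and the numbers $K(X,Y)$ by
\[
 \sum_Sw_S\,\xi_S=\frac{G(\xi)}{m(G(\xi))},\qquad
 \sum_{X,Y}K(X,Y)\,\xi_X\zeta_Y=\log m\big(G(\xi)G(\zeta)\big).
\]
Fix $D$. We regard $K$ as a matrix indexed by nonempty sets of size at most $D$. We let $N(S,T)=m(w_Sw_T)$, indexed by all sets of size at most $D$. The next lemma is a version of the classical diagram formula (see~\cite{PT11}).

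\begin{lemma}\label{lem:wick}
\begin{enumerate}
\item[(a)] If $\deg p\le D$ and $\phi(S)=m(\partial_Sp)$, then $m(p^2)=\langle\phi,N\phi\rangle$.
\item[(b)] We have
\[
 N(S,T)=\sum_{j=0}^D\frac1{j!}\sum\ \prod_{i=1}^jK(X_i,Y_i),
\]
where the inner sum is over ordered partitions $(X_i)$ of $S$ and $(Y_i)$ of $T$ into $j$ nonempty blocks.
\item[(c)] $K(X,Y)$ is a polynomial in the $\kappa(Z)$ with $Z\subseteq X\cup Y$, whose degree and coefficients are bounded in terms of $D$. For any split of $X\cup Y$ into two nonempty parts, each of its monomials contains some $\kappa(Z)$ with $Z$ meeting both parts.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $w_S$ is $x_S$ plus terms of lower degree, so the $w_S$ form a basis. Since $\partial_TG=\xi_TG$, we get $m(\partial_Tw_S)=\mathbf 1[S=T]$. Hence $p=\sum_S\phi(S)w_S$, which gives (a).

The generating function of $N$ is $m(G(\xi)G(\zeta))/(m(G(\xi))\,m(G(\zeta)))$. This equals the exponential of $\sum_{X,Y\ne\emptyset}K(X,Y)\xi_X\zeta_Y$, which gives (b).

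The first claim in (c) follows by expanding the logarithm. For the second, keep only the formal variables indexed by $X\cup Y$, and set $\kappa(Z)=0$ for all $Z$ meeting both parts. Then $m(G(\xi)G(\zeta))$ factors over the two parts. Its logarithm has no mixed terms, so $K(X,Y)=0$ for all values of the other cumulants.
\end{proof}

\section{A local-to-global theorem for pseudo-expectations}\label{sec:l2g}

\begin{theorem}\label{thm:l2g}
For all $\Delta,D,R,C\ge1$ and $\delta,\eps\in(0,1)$ there is $R'$ with the following property. Let $\cH$ have maximum degree at most $\Delta$. Suppose that $|\kappa|\le C$, and that $\kappa(Z)=0$ whenever $\diam Z>R$. Suppose also that for every ball $U$ of radius $R'$, the principal submatrix of $N$ indexed by subsets of $U$ is $\succeq\delta I$. Then there is a pseudo-expectation of degree $2D$ with $|\pE x_S-m(x_S)|\le\eps$ for all $|S|\le2D$.
\end{theorem}

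In this section, constants depend only on $\Delta,D,R,C,\delta$. A small parameter $\eta\in(0,1)$ is chosen after all of them, and $R'$ is chosen last.

Let $R_1=2DR$. By Lemma~\ref{lem:wick}(c), $K(X,Y)=0$ when $\diam(X\cup Y)>R_1$. Call $S$ and $T$ \emph{close} if every point of either set is within $R_1$ of the other set. Lemma~\ref{lem:wick}(b) now has two consequences. First, $N(S,T)=0$ unless $S$ and $T$ are close. So each row of $N$ has $O(1)$ nonzero entries, each of size $O(1)$, and $\|N\|\le\Lambda$ for a constant $\Lambda\ge1$. Second,
\begin{equation}\label{eq:factor}
 N(S_1\cup S_2,T_1\cup T_2)=N(S_1,T_1)\,N(S_2,T_2)
\end{equation}
whenever $S_1\cup T_1$ and $S_2\cup T_2$ are at distance more than $R_1$. Put $\delta_1=(\delta/2)^D$.

\subsection{Separating the clusters}

A \emph{$t$-cluster} is a nonempty set of at most $D$ variables that is connected under the relation ``distance at most $t$''. Every set of at most $D$ variables splits into its \emph{$t$-components}. Let $N_t$ be the principal submatrix of $N$ indexed by $t$-clusters. If $S$ has $t$-components $S_1,\dots,S_j$, define
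\[
 \iota_t e_S=\frac1{\sqrt{j!}}\sum_{\sigma\in\mathfrak S_j}e_{S_{\sigma(1)}}\otimes\dots\otimes e_{S_{\sigma(j)}} .
\]
The map $\iota_t$ is an isometry. Let $N^{(t)}=\iota_t^\top\big(\bigoplus_{j=0}^DN_t^{\otimes j}\big)\iota_t$. Thus $N^{(t)}(S,T)$ is the permanent of $(N(S_i,T_{i'}))_{i,i'}$ if $S$ and $T$ have equally many $t$-components, and is $0$ otherwise.

\begin{lemma}\label{lem:IMS}
There is a constant $L$ such that, with $\cT=\{4R_1,8R_1,\dots,4LR_1\}$,
\[
 \Big\|N-\avg_{t\in\cT}N^{(t)}\Big\|\le\delta_1/4 .
\]
\end{lemma}

\begin{proof}
Both $N(S,T)$ and $N^{(t)}(S,T)$ vanish unless $S$ and $T$ are close, and both are bounded independently of $t$. Say that $t$ is \emph{good} for $S$ if no distance between two points of $S$ lies in $(t-2R_1,t+2R_1]$. At most $D^2$ elements of $\cT$ are not good for $S$.

Let $t$ be good for $S$, and let $T$ be close to $S$. The $t$-components $S_i$ of $S$ are $(t-2R_1)$-connected, and they are more than $t+2R_1$ apart. Let $T_i$ be the set of points of $T$ within $R_1$ of $S_i$. The $T_i$ are nonempty, $t$-connected, and more than $t$ apart, so they are the $t$-components of $T$. Also $N(S_i,T_{i'})=0$ for $i\ne i'$. By~\eqref{eq:factor}, $N^{(t)}(S,T)=\prod_iN(S_i,T_i)=N(S,T)$.

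The matrix in the statement is therefore symmetric, with $O(1)$ nonzero entries in each row, each of size $O(1/L)$.
\end{proof}

\subsection{Outliers}

For $t\in\cT$, let $\Pi_t$ be the spectral projection of $N_t$ onto its eigenvalues less than $\delta/2$.

\begin{lemma}\label{lem:diag}
If $R'$ is large enough in terms of $\eta$, then $\Pi_t(X,X)\le\eta$ for all $t\in\cT$ and all $t$-clusters $X$.
\end{lemma}

\begin{proof}
Choose a polynomial $q$ that is nonnegative on $[-\Lambda,\Lambda]$, at least $1$ on $[-\Lambda,\delta/2]$, and at most $\eta$ on $[\delta,\Lambda]$. Then $\Pi_t\preceq q(N_t)$. The entry $q(N_t)(X,X)$ involves only clusters inside a ball $U$ of radius $Dt+R_1\deg q$. It is unchanged if we replace $N_t$ by its principal submatrix on the clusters in $U$. For large $R'$, that submatrix has its spectrum in $[\delta,\Lambda]$.
\end{proof}

Let $\phi$ be a vector indexed by sets of size at most $D$, extended by $0$ to larger sets. Define $\phi_S(X)=\phi(S\cup X)$ if $S\cap X=\emptyset$, and $\phi_S(X)=0$ otherwise. In the expression $\Pi_t\phi_S$, the index $X$ runs over $t$-clusters.

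\begin{lemma}\label{lem:garding}
Let $\Lambda_1=2(\Lambda^D+1)$. If $\eta$ is small enough, then for all $\phi$,
\[
 \langle\phi,N\phi\rangle\ge\frac{\delta_1}2\|\phi\|^2-\Lambda_1\sum_{t\in\cT}\sum_S\|\Pi_t\phi_S\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi_t^{(i)}$ act as $\Pi_t$ on the $i$th tensor factor. Checking on tensor products of eigenvectors gives, for $j\le D$,
\[
 N_t^{\otimes j}\succeq\delta_1I-(\Lambda^D+1)\sum_{i=1}^j\Pi_t^{(i)} .
\]
Let $\phi_{t,S}$ be the restriction of $\phi_S$ to the $t$-clusters at distance more than $t$ from $S$. The $j$th component of $\iota_t\phi$ takes the value $\phi(X_1\cup\dots\cup X_j)/\sqrt{j!}$ on tuples of clusters that are pairwise more than $t$ apart, and is $0$ elsewhere. There are $j$ choices of $i$, and each set $S$ with $j-1$ components arises from $(j-1)!$ orderings of the other factors. Hence
\[
 \langle\phi,N^{(t)}\phi\rangle\ge\delta_1\|\phi\|^2-(\Lambda^D+1)\sum_S\|\Pi_t\phi_{t,S}\|^2 .
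\]
The vector $\phi_S-\phi_{t,S}$ is supported on $O(1)$ clusters. By Lemma~\ref{lem:diag}, its image under $\Pi_t$ has squared norm $O(\eta)\|\phi_S\|^2$. Also $\sum_S\|\phi_S\|^2\le2^D\|\phi\|^2$. So
\[
 \sum_S\|\Pi_t\phi_{t,S}\|^2\le2\sum_S\|\Pi_t\phi_S\|^2+O(\eta)\|\phi\|^2 .
\]
Average over $t$ and apply Lemma~\ref{lem:IMS}.
\end{proof}

\subsection{Perturbing the cumulants}

We need two standard facts~\cite{Jan97} about a polynomial $q$ of degree at most $D$ in independent standard Gaussians:
\begin{equation}\label{eq:gauss}
 \E\|\nabla q\|^2\le D\,\E q^2,\qquad \|q\|_{L^4}\le3^{D/2}\|q\|_{L^2}.
\end{equation}
The first is immediate from the Hermite expansion, and the second is hypercontractivity.

\begin{proof}[Proof of Theorem~\ref{thm:l2g}]
Let $\beta=4D\Lambda_1/\delta_1$. For $t\in\cT$, let $z_t$ be independent standard Gaussian vectors indexed by $t$-clusters. Put
\[
 g=\sqrt\beta\sum_{t\in\cT}\Pi_tz_t ,
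\]
where each summand is extended by $0$ to all other sets. Each $g(X)$ has variance at most $\beta L\eta$. Let $m_g$ be the functional with cumulants $\kappa+g$, and let $N_g$ be its matrix. Define $\pE=\E\,m_g$. Then $\pE1=1$, and $|\pE x_S-m(x_S)|=O(\sqrt\eta)$ for $|S|\le2D$. It remains to prove positivity.

Fix $p$ of degree at most $D$, and put $\phi^g(S)=m_g(\partial_Sp)$. This is a polynomial of degree at most $D$ in the $z_t$. By Lemma~\ref{lem:wick}(a), $\pE p^2=\E\langle\phi^g,N_g\phi^g\rangle$.

The formula for moments in terms of cumulants gives $\partial m_g(q)/\partial g(X)=m_g(\partial_Xq)$ for every polynomial $q$. Thus $\partial\phi^g(S)/\partial g(X)=\phi^g_S(X)$, and
\[
 \nabla_{z_t}\,\phi^g(S)=\sqrt\beta\,\Pi_t\phi^g_S .
\]
The first inequality in~\eqref{eq:gauss} gives $\beta\sum_t\E\|\Pi_t\phi_S^g\|^2\le D\,\E\,\phi^g(S)^2$. Summing over $S$ and using Lemma~\ref{lem:garding}, we obtain
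\begin{equation}\label{eq:pos}
 \E\langle\phi^g,N\phi^g\rangle\ge\Big(\frac{\delta_1}2-\frac{D\Lambda_1}\beta\Big)\E\|\phi^g\|^2=\frac{\delta_1}4\,\E\|\phi^g\|^2 .
\end{equation}

Finally we compare $N_g$ with $N$. The cumulants $\kappa+g$ vanish on sets of diameter more than $4DLR_1$. So $N_g-N$ is supported on a deterministic symmetric pattern with $O(1)$ entries in each row. Each entry is a polynomial in $O(1)$ coordinates of $g$, with bounded degree and coefficients and no constant term. It therefore has $L^2$ norm $O(\sqrt\eta)$. By H\"older's inequality and the second inequality in~\eqref{eq:gauss},
\[
 \big|\E\,(N_g-N)(S,T)\,\phi^g(S)\,\phi^g(T)\big|\le O(\sqrt\eta)\,\|\phi^g(S)\|_{L^2}\|\phi^g(T)\|_{L^2}.
\]
The sum of these terms over the pattern is $O(\sqrt\eta)\,\E\|\phi^g\|^2$. Together with~\eqref{eq:pos}, this gives $\pE p^2\ge0$ once $\eta$ is small enough.
\end{proof}

\section{Lower bounds up to the Kesten--Stigum threshold}\label{sec:KS}

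\begin{theorem}\label{thm:KS}
Let $(\cI_n)$ be instances with uniformly bounded degrees and payoffs, whose constraint graphs are locally tree-like. Suppose that they carry broadcast models of values $\mathrm{val}_n$ which form a KS family. Then for every fixed $D$,
\[
 \SOS_{2D}(\cI_n)\ge\mathrm{val}_n-o(1).
\]
\end{theorem}

We first work on a tree. In the next three subsections, fix $\Delta,D,C\geq1$ and $\theta,\rho\in(0,1)$. Constants depend only on these. Take a $(C,\theta)$-bounded model on a finite tree of maximum degree at most $\Delta$. Let $y_v$ be the spins, and let $x_v$ be $y_v$ times an independent sign of mean $\rho$. Let $m$ be expectation over $x$, with associated $\kappa,K,N$. Let $\kappa^R(Z)=\kappa(Z)$ if $|Z|\le2D$ and $\diam Z\le R$, and let $\kappa^R(Z)=0$ otherwise. It has associated matrices $K^R,N^R$.

\subsection{Strict positivity}

\begin{lemma}\label{lem:strict}
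$N\succeq(1-\rho^2)^DI$.
\end{lemma}

\begin{proof}
Given $y$, the $x_v$ are independent, with means $\rho y_v$ and variances $1-\rho^2$. Expanding $p$ about the point $\rho y$ gives
\[
 \E p(x)^2=\sum_S(1-\rho^2)^{|S|}\,\E\big[(\partial_Sp)(\rho y)^2\big]\ge\sum_S(1-\rho^2)^{|S|}\big(\E\,\partial_Sp(x)\big)^2 .
\]
Now use Lemma~\ref{lem:wick}(a).
\end{proof}

\subsection{Bounding the cumulants}

Root the tree anywhere. Given nonempty sets $X,Y$ of size at most $D$, consider the smallest subtree containing $X\cup Y$, and let $o$ be its vertex nearest the root. Mark $o$, the points of $X\cup Y$, and the branch points of the subtree. The marked vertices cut the subtree into at most $4D$ paths, which we call \emph{segments}. Put
\[
 t(\gamma)=\min(1,C\|M_\gamma\|),\qquad W(X,Y)=\prod_{\text{segments }\gamma}t(\gamma).
\]
The number $t(\gamma)$ does not depend on the direction of $\gamma$.

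\begin{lemma}\label{lem:cumbound}
Both $|K(X,Y)|$ and $|K^R(X,Y)|$ are $O(W(X,Y))$, uniformly in $R$.
\end{lemma}

\begin{proof}
Let $e,e'$ be the first and last edges of a segment $\gamma$. All states have probability at least $1/C$, so the joint density of their states with respect to $\pi_e\otimes\pi_{e'}$ is at least $1-C\|M_\gamma\|$. Their joint law is therefore
\[
 (1-t(\gamma))\,\pi_e\otimes\pi_{e'}+t(\gamma)\,\nu_\gamma
\]
for some coupling $\nu_\gamma$ of $\pi_e$ and $\pi_{e'}$. The law of the spins on $X\cup Y$ is obtained by gluing these couplings to the laws at the marked vertices.

Replace each $t(\gamma)$ by a free parameter $t_\gamma\in[0,1]$. We still obtain a probability law, and its moments are affine in each parameter. For $Z\subseteq X\cup Y$, the cumulant $\kappa(Z)$ becomes a polynomial of bounded degree that is bounded on the unit cube. Hence its coefficients are bounded. If $Z$ has points on both sides of $\gamma$, the polynomial vanishes at $t_\gamma=0$ by independence, so it is divisible by $t_\gamma$. It follows that
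\[
 |\kappa^R(Z)|\le|\kappa(Z)|\le O(1)\prod_{\gamma\text{ separating }Z}t(\gamma).
\]
Every segment separates $X\cup Y$. By Lemma~\ref{lem:wick}(c), each monomial of $K(X,Y)$ or $K^R(X,Y)$ therefore picks up every factor $t(\gamma)\le1$ at least once.
\end{proof}

\subsection{Truncation}

Let $W_\ell$ keep the entries of $W$ whose subtree has exactly $\ell$ edges.

\begin{lemma}\label{lem:haagerup}
$\|W_\ell\|\le(\ell+1)^{O(1)}\cdot O(\theta^{\ell/2})$.
\end{lemma}

\begin{proof}
Fix an ordering of the variables. The \emph{type} of $(X,Y)$ is the isomorphism class of its subtree, rooted at $o$, with the positions of the ordered elements of $X$ and of $Y$ recorded. There are $O((\ell+1)^{4D})$ types with $\ell$ edges, so it suffices to treat one type. Write $|\gamma|$ for the number of edges of $\gamma$, and put $B_\gamma=\Delta C^3\theta^{|\gamma|-1}$. The sum of $t^2$ over all paths of $|\gamma|$ edges from a fixed vertex is at most $B_\gamma$.

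Let $T_X$ be the union of the paths from $X$ to $o$, and define $T_Y$ likewise. Each segment lies in $T_X$ only, in $T_Y$ only, or in both. Factor $W=W_XW_YW_{XY}$ accordingly. Then $W_{XY}\le\prod_{\text{both}}B_\gamma^{1/2}$.

The type and $X$ determine $T_X$, since every vertex of $T_X$ is an ancestor, at a specified height, of a specified element of $X$. We can then enumerate $Y$ by choosing the remaining segments one at a time, each starting at a vertex already known. Therefore $\sum_YW_Y^2\le\prod_{T_Y\text{ only}}B_\gamma$ for each $X$, and symmetrically with $X$ and $Y$ exchanged. For vectors $\phi,\psi$, with all sums over pairs of the given type, Cauchy--Schwarz gives
\begin{align*}
 \sum|\phi(X)\psi(Y)|\,W(X,Y)
 &\le\max W_{XY}\cdot\Big(\sum\phi(X)^2W_Y^2\Big)^{1/2}\Big(\sum\psi(Y)^2W_X^2\Big)^{1/2}\\
 &\le\|\phi\|\,\|\psi\|\prod_\gamma B_\gamma^{1/2}.
\end{align*}
The last product is $O(\theta^{\ell/2})$.
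\end{proof}

\begin{proposition}\label{prop:tree}
There is a constant $R\ge2$ such that $N^R\succeq\frac12(1-\rho^2)^DI$.
\end{proposition}

\begin{proof}
The matrices $K$ and $K^R$ agree on entries with $\diam(X\cup Y)\le R$. Lemmas~\ref{lem:cumbound} and~\ref{lem:haagerup} show that $\|K\|$ and $\|K^R\|$ are $O(1)$, and that
\[
 \|K-K^R\|\le O(1)\sum_{\ell>R}\|W_\ell\| ,
\]
which tends to $0$ as $R\to\infty$, uniformly over trees and models.

Let $J_j$ send $e_S$ to the sum of $e_{X_1}\otimes\dots\otimes e_{X_j}$ over the ordered partitions of $S$ into $j$ nonempty blocks. Distinct $S$ have orthogonal images, so $\|J_j\|=O(1)$. Lemma~\ref{lem:wick}(b) says that $N=\sum_{j\le D}J_j^\top K^{\otimes j}J_j/j!$, and likewise for $N^R$. So $\|N-N^R\|\to0$ uniformly, and Lemma~\ref{lem:strict} finishes the proof.
\end{proof}

\subsection{Passing to finite graphs}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
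Let $\Delta$ bound the degrees. By monotonicity we may assume $D\ge\Delta$. Fix $\eps\in(0,1)$.

At each constraint replace $\mu_f$ by $(1-\eps)\mu_f+\eps\bigotimes_{e\ni f}\pi_e$. This multiplies each transfer operator through a constraint by $1-\eps$. A walk $(e_0,\dots,e_\ell)$ passes through at least $(\ell-1)/2$ constraints. So the new models are all $(C,\theta)$-bounded for some $C$ and some $\theta<1$. Set $\rho=1-\eps$. The two kinds of noise change the value by $O(\eps)$.

Take $R$ from Proposition~\ref{prop:tree}. Take $R'\ge R$ from Theorem~\ref{thm:l2g}, with $\delta=\frac12(1-\rho^2)^D$ and with a bound on cumulants of order at most $2D$. Split each constraint lying on a cycle of length at most $4R'+4$ into leaves, one for each incident edge. This affects an $o(1)$ fraction of the constraints and preserves $(C,\theta)$-boundedness. In the resulting graph, every ball of radius $R'$ is an isometrically embedded tree.

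For $|Z|\le2D$ with $\diam Z\le R$, let $\kappa(Z)$ be the cumulant of the noisy spins, computed on any subtree of diameter at most $2R'$ containing $Z$. Set all other cumulants to $0$. On the subsets of a ball of radius $R'$, the resulting matrix $N$ is the matrix $N^R$ of the model restricted to that ball. Proposition~\ref{prop:tree} thus verifies the hypothesis of Theorem~\ref{thm:l2g}.

We obtain a pseudo-expectation whose moments on each unsplit constraint are within $\eps$ of those of the noisy model. Each split constraint has $|\pE P_f|\le\max|P_f|$. So $\SOS_{2D}(\cI_n)\ge\mathrm{val}_n-O(\eps)-o(1)$, where the constant in $O(\eps)$ depends only on $\Delta$ and the payoff bound.
\end{proof}

\section{Broadcast models for two-eigenvalue atoms}\label{sec:models}

In this section each variable is in $c$ atoms. The atoms may differ, but all have eigenvalues $\lambda_1,\lambda_2$.

\subsection{The law on an atom}

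For one atom $A$, call $h_v=x_v(Ax)_v\in\{-k,-k+2,\dots,k\}$ the \emph{field} at $v$.

\begin{lemma}\label{lem:atom}
Suppose that $\mu(x)=2^{-r}\big(1+\rho\sum_{u<v}A_{uv}x_ux_v\big)$ is nonnegative. Under $\mu$, the expected payoff is $\rho$. The spin $x_v$ is uniform and independent of $h_v$. The law $p$ of $h_v$ depends only on $k,s,\rho$, and has mean $\bar h=\rho k$. For $u\ne v$,
\[
 \E[x_u\mid x_v,h_v]=A_{uv}\,\frac{x_vh_v}k,\qquad
 \E[x_uh_u\mid x_v,h_v]=A_{uv}\Big(x_v+\frac sk\,x_vh_v\Big).
\]
\end{lemma}

\begin{proof}
We have $\E x_ux_v=\rho A_{uv}$ for $u\ne v$, which gives the payoff and $\bar h$. Fix $v$. After negating variables, we may assume that $A_{uv}=1$ for all neighbors $u\sim v$. Put $z_u=x_ux_v$ for $u\ne v$. Then $h_v=\sum_{u\sim v}z_u$, and the density of $\mu$ with respect to the uniform law is
\[
 1+\rho h_v+\rho\sum_{u<u',\ u,u'\ne v}A_{uu'}z_uz_{u'} .
\]
As a function of $(x_v,z)$ this does not involve $x_v$, which gives the independence. By~\eqref{eq:quad}, for $u\ne v$ the sum $\sum_{u'\sim v}A_{uu'}$ equals $s$ if $u\sim v$, and $0$ otherwise.

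Let $\varphi$ be any function of $h_v$, and compute under the uniform law, where the $z_u$ with $u\sim v$ are exchangeable. In $\E_\mu\varphi$, only pairs of neighbors of $v$ contribute to the last sum. They contribute equally, with total weight $ks/2$. So $p$ depends only on $k,s,\rho$.

If $u\not\sim v$, then $\E_\mu z_u\varphi=\rho\sum_{u'\sim v}A_{uu'}\E_{\mathrm{unif}}[z_{u'}\varphi]=0$. If $u\sim v$, the pairs of neighbors containing $u$ have total weight $s$, and the others have total weight $ks/2-s$. So $\E_\mu z_u\varphi$ is the same for all $u\sim v$, and it must equal $\E_\mu[h_v\varphi]/k$. This proves the first identity. For the second, apply the first to the terms $w\ne v$ of $x_uh_u=\sum_wA_{uw}x_w$, and use~\eqref{eq:quad}.
\end{proof}

\subsection{Checking the Kesten--Stigum condition}

Let the state of an edge be a pair $(x,h)$, and use Lemma~\ref{lem:atom} at every constraint. At a variable, take a uniform spin together with an independent exchangeable sequence of fields $h_1,\dots,h_c$ with marginal $p$. This model has value $\rho$. Put $\bar Z=ck\rho$, which is the mean of $Z=\sum_ih_i$.

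\begin{lemma}\label{lem:criterion}
Suppose that $p$ is not a point mass, and that for some $y\in[0,1]$:
\begin{enumerate}
\item[(i)] $\E[h_2\mid h_1]=\bar h+\gamma(h_1-\bar h)$, where $\gamma=(y-1)/(c-1)$;
\item[(ii)] $|\bar Z(1-y/c)-(1-y)s|\le(2-y)\sqrt\alpha$;
\item[(iii)] the operator $\varphi\mapsto\E[\varphi(h_2)\mid h_1]$ has norm at most $b^{-1/2}$ on $L_0^2(p)$.
\end{enumerate}
Then these models, on all instances under consideration, form a KS family.
\end{lemma}

\begin{proof}
Let $\cL$ be the span of the functions $x$ and $xh$. By Lemma~\ref{lem:atom} and (i), all transfer operators preserve $\cL$. Their adjoints are also transfer operators, so they preserve $\cL^\perp$ too.

Functions in $\cL^\perp$ have mean zero given $x$. By (iii), each passage through a variable contracts them by $b^{-1/2}$. Their contribution to the sum of squared norms over walks $(e_0,\dots,e_\ell)$ is thus $O(b^{\ell/2}\cdot b^{-\ell/2})=O(1)$.

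On $\cL$, in the basis $(x,xh)$, passage through a variable is $M_1$, and passage through an atom between $u$ and $v$ is $A_{uv}M_2$, where
\[
 M_1=\begin{pmatrix}1&(1-\gamma)\bar h\\0&\gamma\end{pmatrix},\qquad
 M_2=\begin{pmatrix}0&1\\1/k&s/k\end{pmatrix}.
\]
The product $M_1M_2$ has determinant $(1-y)/\alpha$ and trace $(\bar Z(1-y/c)-(1-y)s)/\alpha$. A real quadratic $z^2-Tz+q$ has both roots in the closed unit disk when $|q|\le1$ and $|T|\le1+q$. So (ii) shows that $M_1M_2$ has spectral radius at most $\alpha^{-1/2}$. Only $O(\alpha^{\ell/2})$ walks have all their factors $A_{uv}$ nonzero, and each has norm $O((\ell+1)\alpha^{-\ell/4})$ on $\cL$. Their contribution is $O((\ell+1)^2)$.
\end{proof}

\begin{proposition}\label{prop:largec}
If $c$ is large enough in terms of $r$, there is a KS family of value $(\lambda-2\omega/\sqrt\alpha)/(ck)$.
\end{proposition}

\begin{proof}
Asymptotic notation here refers to $c\to\infty$ with $r$ fixed. Set $\bar Z=\lambda-2\omega/\sqrt\alpha$. Since $\omega\le2(\lambda-a)$, we have $\bar Z\in[a,a+2]$ for large $c$. Also $\rho=\bar Z/(ck)=O(c^{-1/2})$. So Lemma~\ref{lem:atom} applies, and $p$ tends to the law of a sum of $k$ fair signs. In particular its masses $p_j$ are bounded below, and its variance is $\sigma^2=k+o(1)$.

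First choose $Z\in\{a,a+2\}$ with mean $\bar Z$. Its variance is $(\bar Z-a)(a+2-\bar Z)\le\omega+2(\lambda-\bar Z)=(1+o(1))\omega$. Put
\[
 y=\frac{\operatorname{Var}Z}{c\sigma^2}\le(1+o(1))\frac\omega\alpha,\qquad
 p^Z_j=p_j\Big(1+\frac{(Z-\bar Z)(j-\bar h)}{c\sigma^2}\Big).
\]
The vector $p^Z$ is a probability law with mean $Z/c$, and $\E p^Z=p$.

Next choose integer counts $(n_j)$ with $\sum_jn_j=c$ and $\sum_jjn_j=Z$. These equations have an integer solution because $Z\equiv ck\pmod2$. Their integer solutions form a translate of a lattice that depends only on $k$, and this translate affinely spans their real solutions. The vector $cp^Z$ is a real solution. Round its coordinates in a fixed basis of the lattice, at random and without bias. This gives $\E[n_j\mid Z]=cp_j^Z$ and $n_j=cp_j+O(1)$, so the counts are nonnegative. Let $(h_1,\dots,h_c)$ be a uniformly random arrangement with $n_j$ entries equal to $j$.

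Given $Z$, the law of $h_1$ is $p^Z$. Bayes' rule gives $\E[Z\mid h_1]=\bar Z+y(h_1-\bar h)$. Since $(c-1)\E[h_2\mid h_1]=\E[Z\mid h_1]-h_1$, condition (i) of Lemma~\ref{lem:criterion} holds. We have $\Pr[h_1=i,h_2=j]=p_ip_j+O(1/c)$. So the norm in (iii) is $O(1/c)$, which is less than $b^{-1/2}$. Finally, the expression inside the absolute value in (ii) is positive, and it is at most
\[
 \bar Z-s+y|s|=2\sqrt\alpha-\frac{2\omega}{\sqrt\alpha}+y|s|\le(2-y)\sqrt\alpha .\qedhere
\]
\end{proof}

\subsection{Three constraints of small degree}

\begin{proposition}\label{prop:small}
There are KS families of the following values:
\begin{enumerate}
\item[(a)] $a/c$, for single-edge atoms and any $c\ge3$;
\item[(b)] $1$, for the predicate $\sort_4$ and $c\le6$;
\item[(c)] $1$, for the predicate $\nae$ and $c\le13$.
\end{enumerate}
Arbitrary negations of literals are allowed.
\end{proposition}

\begin{proof}
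(a) Here $k=1$, $s=0$, $b=c-1$ and $|a|<c$. Take $\rho=a/c$. At a variable, make a uniformly random set of $(c+a)/2$ fields equal to $1$ and the rest $-1$. Lemma~\ref{lem:criterion} applies with $y=0$ and $\bar Z=a$, since $|a|\le2\sqrt{c-1}$ and the norm in (iii) is $1/(c-1)$.

In (b) and (c) it suffices to treat the largest $c$. For smaller $c$, take a marginal of the law at a variable. This keeps the transfer operators and decreases the number of walks.

(b) Here $k=2$, $s=0$, $c=6$ and $b=15$. With $\rho=\frac12$, the law in Lemma~\ref{lem:atom} is uniform on the satisfying assignments, and $p$ is uniform on $\{0,2\}$. At a variable, make a uniformly random set of three fields equal to $2$. Then $y=0$, $\bar Z=6\le2\sqrt{10}$, and the norm in (iii) is $\frac15\le15^{-1/2}$.

(c) Here $c=13$ and $b=24$. First suppose there are no negations. A satisfied clause has one \emph{lone} variable and a \emph{pair} with the opposite spin. Variables have class $\mathsf A$ or $\mathsf B$, with probabilities $\frac23$ and $\frac13$. The \emph{kind} of a clause lists the class of its lone variable, followed by the classes of its pair. The following table gives the law of the kind, and the exact number of clauses in which a variable plays each role.
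\[
\begin{array}{l|cccc}
\text{kind}&\mathsf{A|AA}&\mathsf{A|AB}&\mathsf{B|AA}&\mathsf{B|BB}\\\hline
\text{probability}&2/13&6/13&4/13&1/13\\
\text{class $\mathsf A$: (lone, in pair)}&(1,2)&(3,3)&(0,4)&(0,0)\\
\text{class $\mathsf B$: (lone, in pair)}&(0,0)&(0,6)&(4,0)&(1,2)
\end{array}
\]
A state consists of the spin and class of the variable, the kind of the clause, and the role. At a variable, choose the class and a uniform spin, and arrange the $13$ prescribed states in random order. At a clause, choose the kind and a uniform spin for the lone variable, and arrange the three states in random order. The two marginals agree. Indeed, ignoring spins, both give weights $2,4,6,6,8$ to the five states of class $\mathsf A$ and $6,4,1,2$ to the four states of class $\mathsf B$, out of $39$, reading the table from left to right. So this is a symmetric model of value $1$.

Let $\QV$ be conditional expectation given the variable's spin and class. Let $\QC$ be conditional expectation given the clause's kind and lone spin. These data determine the multisets of incident states, so $\MV=(13\QV-I)/12$ and $\MC=(3\QC-I)/2$. On the range of $\QV$, the operator $13\QV(3\QC-I)$ sums a function over the $26$ neighboring variables. On functions that are even and odd in the spin, respectively, the table gives its matrices as
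\[
 \begin{pmatrix}16&10\\20&6\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}-4&-4\\-8&-2\end{pmatrix}.
\]
Apart from the eigenvalue $26$ of the constants, its eigenvalues are $-4$ and $-3\pm\sqrt{33}$. Each such eigenvalue $\chi$ satisfies $|\chi-1|\le4+\sqrt{33}<2\sqrt{24}$.

Apply Jordan's lemma to $\QV,\QC$ on $L^2_0(\pi)$. On a two-dimensional block, $24\MV\MC$ has determinant $24$ and trace $\chi-1$ for one of these $\chi$. Its eigenvalues thus have modulus $\sqrt{24}$. A one-dimensional block with $\QV=1$ would give $\chi\in\{-13,26\}$, so there is none. A one-dimensional block with $\QV=0$ gives the eigenvalue $1$ or $-2$. Hence $\MV\MC$ has spectral radius $24^{-1/2}$.

To allow negations, flip the spin of the state at each negated position of a clause. The flip preserves $\pi$ and commutes with $\MV$ and $\MC$, so no norm $\|M_\gamma\|$ changes.
\end{proof}

\section{Upper bounds}\label{sec:upper}

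\subsection{A parity certificate}

\begin{lemma}\label{lem:parity}
Let $\cI$ be a $c$-constraint-regular two-eigenvalue instance with $\spec(A)\subseteq[\lambda_-,\lambda_+]$. Let $a\equiv ck\pmod2$ be an integer with $2a+2>\lambda_++\lambda_-$. For $D\ge ck+1$,
\[
 ck\cdot\SOS_{2D}(\cI)\le\lambda_+-\frac{(\lambda_+-a)(a+2-\lambda_+)}{2a+2-\lambda_+-\lambda_-}.
\]
\end{lemma}

\begin{proof}
Let $Z_v=x_v(Ax)_v$, so that $Z_v^2=(Ax)_v^2$. Put $\bar Z=\pE\avg_vZ_v$, which is $ck$ times the objective. The function $Z_v$ depends on at most $ck+1$ variables and takes values in $ck+2\Z$. So $\pE(Z_v-a)(Z_v-a-2)\ge0$. Also $(\lambda_+I-A)(A-\lambda_-I)\succeq0$. These two facts give
\[
 (2a+2)\bar Z-a(a+2)\ \le\ \pE\avg_v(Ax)_v^2\ \le\ (\lambda_++\lambda_-)\bar Z-\lambda_+\lambda_- .
\]
Rearranging proves the lemma.
\end{proof}

\subsection{From pseudo-expectations to broadcast models}\label{sec:converse}

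Let $\cH$ be $(c,r)$-biregular. On functions of the edges of $\cH$, let $\QV$ and $\QC$ be the projections that average over the edges at the same variable and at the same constraint, respectively. Put
\begin{equation}\label{eq:MQ}
 \MV=\frac{c\QV-I}{c-1},\qquad\MC=\frac{r\QC-I}{r-1}.
\end{equation}
The square of the nonbacktracking matrix of $\cH$ is $b(\MV\MC\oplus\MC\MV)$. Let $\varrho(\cH)$ be the spectral radius of $\MV\MC$ on mean-zero functions. Fact~\ref{fact:spec}(c) says that whp $\varrho(\cH)\le b^{-1/2}+o(1)$.

\begin{theorem}\label{thm:converse}
Let $\cI_i$ be instances with symmetric payoff $P$, on $(c,r)$-biregular graphs with $\varrho(\cH_i)\le b^{-1/2}+o(1)$. If $D_i\to\infty$, then $\limsup_i\SOS_{2D_i}(\cI_i)\le\tau(P,c)$.
\end{theorem}

Pass to a subsequence on which the values converge to their upper limit $\tau'$, and take optimal pseudo-expectations $\pE_i$. Let $\mathcal X$ be the space of infinite $(c,r)$-biregular trees with spins on the variables and a root edge, up to isomorphism. A function on $\mathcal X$ is \emph{local} if it depends only on a ball around the root edge. For example, $P$ is local when evaluated at the root's constraint. Define $\QV,\QC$ on local functions by averaging over re-rootings, and define $\MV,\MC$ by~\eqref{eq:MQ}. For a probability measure $z$ on $\mathcal X$, write $z(\varphi)=\int\varphi\,dz$.

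\begin{lemma}\label{lem:limit}
There is a probability measure $z$ on $\mathcal X$ with $z(P)\ge\tau'$, for which $\QV$ and $\QC$ are orthogonal projections on $L^2(z)$, and such that on $L^2_0(z)$
\begin{equation}\label{eq:powers}
 \|(\MV\MC)^\ell\|\le(\ell+1)\varrho^{\ell-1}\qquad\text{for all $\ell\ge1$ and all $\varrho>b^{-1/2}$}.
\end{equation}
\end{lemma}

\begin{proof}
For an assignment $x$ on $\cH_i$, let $\varphi_x(e)$ be the value of $\varphi$ on the universal cover of $(\cH_i,x)$ rooted at $e$. Let $z_x(\varphi)=\avg_e\varphi_x(e)$. For local $\varphi$, these are polynomials in $x$ of degree bounded independently of $i$. The map $\varphi\mapsto\varphi_x$ commutes with $\QV$ and $\QC$.

Use as coordinates for $z$ the countably many numbers $z(\varphi)$, where $\varphi$ is the indicator of a ball type. Passing to a further subsequence, define $\Phi(w)=\lim_i\pE_i\,w(z_x)$ for every polynomial $w$ in these coordinates. For an indicator $\varphi$, both $z_x(\varphi)$ and $1-z_x(\varphi)$ are sums of squares of bounded degree. So $\Phi$ is nonnegative on $w^2$, on $w^2z(\varphi)$, and on $w^2(1-z(\varphi))$. Multiplication by the coordinates therefore gives commuting positive contractions for the inner product $\Phi(ww')$. By the spectral theorem, $\Phi$ is expectation over a random point $z\in[0,1]^{\mathbb N}$.

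Suppose that $q(z_x)$ is a sum of squares of bounded degree for all large $i$. Then $\Phi(w^2q)\ge0$ for all $w$, so $q(z)\ge0$ almost surely. In particular, every polynomial identity satisfied by all $z_x$ holds almost surely. Thus $z$ is almost surely a probability measure on $\mathcal X$ with $z(\varphi\,Q\psi)=z(\psi\,Q\varphi)$ for all local $\varphi,\psi$ and $Q\in\{\QV,\QC\}$. Being idempotent, these two operators extend to orthogonal projections.

Fix $\ell$ and $\varrho\in(b^{-1/2},1)$. Put $B=(\MV\MC)^\ell$ and $\beta=(\ell+1)\varrho^{\ell-1}$. For large $i$, Jordan's lemma writes $\MV\MC$, on mean-zero functions on $\cH_i$, as an orthogonal sum of blocks of size at most $2$. Each has norm at most $1$ and spectral radius at most $\varrho$. Triangularizing the blocks gives $\|B\|\le\beta$ on that space. Hence, for local $\varphi$,
\[
 \beta^2\big(z_x(\varphi^2)-z_x(\varphi)^2\big)-\big(z_x((B\varphi)^2)-z_x(\varphi)^2\big)
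\]
is a positive semidefinite quadratic form in the $\varphi_x(e)$. It is thus a sum of squares of bounded degree, and the corresponding inequality holds for $z$ almost surely. Using countable dense sets of $\varphi$ and $\varrho$, we see that~\eqref{eq:powers} holds almost surely. Since $\E z(P)=\tau'$, some such $z$ has $z(P)\ge\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
We approximate the measure $z$ of Lemma~\ref{lem:limit} by a symmetric model. Let $E_t$ be conditional expectation on $L^2(z)$ given the ball of radius $t$ around the root edge. For a large integer $L$, put $\Theta=\frac1L\sum_{t=1}^LE_t$.

Each $Q\in\{\QV,\QC\}$ is self-adjoint and maps the range of $E_t$ into that of $E_{t+1}$. So $Q$ is block tridiagonal with respect to the ranges of $E_1,E_2-E_1,E_3-E_2,\dots$. On these ranges $\Theta$ acts by scalars, and consecutive scalars differ by at most $1/L$. Hence $\|\Theta Q-Q\Theta\|\le2/L$. On $L^2_0(z)$ we obtain
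\[
 \|(\Theta\MV\Theta\MC)^\ell\|\le\|(\MV\MC)^\ell\|+O(\ell^2/L).
\]
Fix $\eps\in(0,1)$. In~\eqref{eq:powers}, choose $\varrho$ close to $b^{-1/2}$, then $\ell$ large, and then take $L$ large. This makes the spectral radius of $\Theta\MV\Theta\MC$ on $L^2_0(z)$ at most $b^{-1/2}/(1-\eps)$.

Now sample a tree from $z$. Give each edge an independent uniform $t\in\{1,\dots,L\}$. Let its state be $t$ together with the type of the ball of radius $t$ around it, and let the spin of this state be the spin of the edge's variable. Let $\pi$ be the law of the root's state, with null states discarded. The law at a variable is that of the states of the $c$ edges at the root's variable, in random order. The law at a constraint is defined likewise. Both have marginals $\pi$, because $z(Q\varphi)=z(\varphi)$. This is a symmetric model of value $z(P)$.

Define $J:L^2_0(\pi)\to L^2_0(z)$ by $J\varphi=\avg_t\varphi(t,\cdot)$. Then $(J^*\psi)(t,\cdot)=E_t\psi$, so $JJ^*=\Theta$. The radii of distinct edges are independent, so the model's transfer operators are $J^*\MV J$ and $J^*\MC J$. Their product has the same nonzero spectrum as $\Theta\MV\Theta\MC$.

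Finally, mix the law at a constraint with $\pi^{\otimes r}$, giving the latter weight $\eps$. The spectral radius becomes at most $b^{-1/2}$, and the value changes by at most $2\eps\max|P|$. Thus $\tau(P,c)\ge\tau'-2\eps\max|P|$ for every $\eps$.
\end{proof}

\section{The Sum-of-Squares value for random regular CSPs}

We now assemble the theorems of the introduction. Theorem~\ref{thm:KS} applies whp in each of our random models, since they are locally tree-like in probability.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Theorem~\ref{thm:KS} applied to Proposition~\ref{prop:largec}. For the upper bound, take $c_0\ge r$ and apply Lemma~\ref{lem:parity} with the interval from Fact~\ref{fact:spec}(a). The numerator there tends to $\omega$. The denominator tends to $2a+2-2s$, which lies in $(4\sqrt\alpha-2,\,4\sqrt\alpha+2]$. Lastly, $\omega=0$ exactly when $\lambda=a$.
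\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxcut}]
The atoms are negative edges, so $A$ is minus the adjacency matrix. The fraction of edges cut is $\frac12+\frac12\avg_fP_f$. The lower bound follows from Theorem~\ref{thm:KS} and Proposition~\ref{prop:small}(a). By Fact~\ref{fact:spec}(b), whp $\spec(A)\subseteq[-d,\lambda+o(1)]$, where $\lambda=2\sqrt{d-1}$. This gives the matching upper bound when $\lambda=a$. Otherwise $\omega>0$, and Lemma~\ref{lem:parity} gives
\[
 d\cdot\SOS_{2D}\le\lambda-\frac{\omega}{2a+2-\lambda+d}+o(1).
\]
If $2\sqrt{d-1}$ is an integer, then $d-1$ is a square and that integer is even. So $\lambda=a$ exactly when $d-1$ is a square and $d$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thresholds}]
Apply Theorem~\ref{thm:KS} to parts (b) and (c) of Proposition~\ref{prop:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
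For the lower bound, apply Theorem~\ref{thm:KS} to an admissible symmetric model of value at least $\tau(P,c)-\eps/2$. Suppose that the upper bound fails for every $D$. Then for each large $D$, the event $\SOS_{2D}>\tau(P,c)+\eps$ has probability bounded away from $0$ along a sequence of sizes. By Fact~\ref{fact:spec}(c), some instance in this event has $\varrho(\cH)\le b^{-1/2}+1/D$. These instances contradict Theorem~\ref{thm:converse}.
\end{proof}

\begin{remark}
Let $G_0$ be a connected, nonbipartite, $d$-regular Ramanujan graph with a given cut. It defines a symmetric model whose states are the directed edges of $G_0$, with the spin given by the side of the tail. A variable sees the edges out of a random vertex, in random order, and a constraint sees a random directed edge and its reverse. Then $(d-1)\MV\MC$ is the nonbacktracking operator of $G_0$, up to transposition. By the Ihara--Bass formula, its spectral radius on mean-zero functions is at most $\sqrt{d-1}$. So the SoS value of $\maxcut$ on a random $d$-regular graph is, at every constant degree, whp at least the maximum cut fraction of $G_0$ minus $o(1)$. This proves, for constant-degree SoS, the $\maxcut$ hardness that Kunisky and Yu~\cite{KY24} deduce from their conjecture.
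\end{remark}

\begin{thebibliography}{BBKMW21}

\bibitem[Arv77]{Arv77} W.~Arveson. Notes on extensions of $C^*$-algebras. \emph{Duke Math. J.} 44, 1977.

\bibitem[BBKMW21]{BBKMW21} A.~Bandeira, J.~Banks, D.~Kunisky, C.~Moore, and A.~Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{COLT}, 2021. arXiv:2008.12237.

\bibitem[BDH22]{BDH22} G.~Brito, I.~Dumitriu, and K.~D.~Harris. Spectral gap in random bipartite biregular graphs and applications. \emph{Combin. Probab. Comput.} 31, 2022. arXiv:1804.07808.

\bibitem[Bor20]{Bor20} C.~Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem[BSV15]{BSV15} \'A.~Backhausz, B.~Szegedy, and B.~Vir\'ag. Ramanujan graphings and correlation decay in local algorithms. \emph{Random Structures Algorithms} 47, 2015. arXiv:1305.6784.

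\bibitem[CFKS87]{CFKS87} H.~Cycon, R.~Froese, W.~Kirsch, and B.~Simon. \emph{Schr\"odinger Operators}. Springer, 1987.

\bibitem[DMOSS19]{DMOSS19} Y.~Deshpande, A.~Montanari, R.~O'Donnell, T.~Schramm, and S.~Sen. The threshold for SDP-refutation of random regular NAE-3SAT. \emph{SODA}, 2019. arXiv:1804.05230.

\bibitem[Fri08]{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem[Haa79]{Haa79} U.~Haagerup. An example of a non nuclear $C^*$-algebra, which has the metric approximation property. \emph{Invent. Math.} 50, 1979.

\bibitem[Jan97]{Jan97} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[KPX24]{KPX24} P.~Kothari, A.~Potechin, and J.~Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. \emph{STOC}, 2024.

\bibitem[KY24]{KY24} D.~Kunisky and X.~Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012, 2024.

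\bibitem[MOP20]{MOP20} S.~Mohanty, R.~O'Donnell, and P.~Paredes. The SDP value for random two-eigenvalue CSPs. \emph{STACS}, 2020. arXiv:1906.06732.

\bibitem[MOSW21]{MOSW21} A.~Musipatla, R.~O'Donnell, T.~Schramm, and X.~Wu. The SDP value of random 2CSPs. arXiv:2108.01038, 2021.

\bibitem[MRX20]{MRX20} S.~Mohanty, P.~Raghavendra, and J.~Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. \emph{STOC}, 2020. arXiv:1911.01411.

\bibitem[MS16]{MS16} A.~Montanari and S.~Sen. Semidefinite programs on sparse random graphs and their application to community detection. \emph{STOC}, 2016.

\bibitem[NRT25]{NRT25} A.~Nagda, P.~Raghavan, and A.~Thakurta. Reinforced generation of combinatorial structures: hardness of approximation. arXiv:2509.18057, 2025.

\bibitem[PT11]{PT11} G.~Peccati and M.~Taqqu. \emph{Wiener Chaos: Moments, Cumulants and Diagrams}. Springer, 2011.

\bibitem[Yu26]{Yu26} X.~Yu. Analysis of polynomial threshold functions on random regular graphs: computational complexity of detecting noisy random lifts. arXiv:2608.28539, 2026.

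\end{thebibliography}

\end{document}
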